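\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{When is Every Separable Subalgebra of a Corona\\ its Own Bicommutant?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the corona of a $\sigma$-unital $C^*$-algebra $A$, this happens exactly when the corona is prime, or equivalently when one of any two orthogonal ideals of $A$ has a local unit. In particular Pedersen's question of 1988, whether Voiculescu's bicommutant theorem holds in every simple corona, has a positive answer. For arbitrary $\sigma$-unital $A$ we compute the bicommutant of every separable subalgebra of the corona and give an exact distance formula.
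\end{abstract}

\section*{0 Introduction}

Let $A$ be a non-unital, $\sigma$-unital $C^*$-algebra, $M(A)$ its multiplier algebra, and $Q=M(A)/A$ its corona. By a \emph{subalgebra} of a unital $C^*$-algebra we mean a $C^*$-subalgebra containing the identity, and ideals are closed and two-sided. For a subalgebra $S$ of $Q$, let $S'$ be the set of elements of $Q$ that commute with $S$, and let $S''=(S')'$.

Voiculescu \cite{V} deduced from his non-commutative Weyl--von Neumann theorem that $S''=S$ for every separable subalgebra $S$ of the Calkin algebra, and Arveson \cite{Ar} added a formula for the distance to $S$. Pedersen \cite{P2} asked whether $S''=S$ still holds when the Calkin algebra is replaced by any simple corona of a $\sigma$-unital algebra. Giordano and Ng \cite{GN} answered this when $A$ is stable. Kucerovsky and Mathieu \cite{KM} proved the bicommutant theorem for a wide class of coronas of separable algebras, including those of simple stable algebras. Farah \cite{F} proved the analogous theorem for ultraproducts of primitive unital $C^*$-algebras. As far as we know, Pedersen's question has remained open in general, and the coronas for which the theorem holds have not been determined.

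Some hypothesis is needed, since $S''$ always contains the center of $Q$. We show in Theorem 2.6 that the right hypothesis is primeness of $Q$, and we express it in terms of the ideals of $A$. It is satisfied when $Q$ is simple and when $A$ is prime. With no hypothesis on $Q$, Theorem 2.5 shows that an element belongs to $S''$ if and only if its image in each primitive quotient of $Q$ belongs to the image of $S$. We make no assumption of stability, nuclearity or pure infiniteness, and no absorption theorem is used.

Our starting point is Brown's solution \cite{B} of a different problem, namely when every quasi-multiplier of $A$ is a multiplier. He cuts $A$ into spectral bands of a strictly positive element. If the relevant ideals have no local units, he finds norm one elements that link a bounded region to bands nearer and nearer to infinity, and their orthogonal sum is a one-sided multiplier that is not a multiplier. If both ends of the links are sent to infinity, the sum is a multiplier that survives in $Q$. This gives the primeness criterion, and sums of the same kind give the required elements of $S'$. To supply the summands we construct almost commuting elements explicitly, using the operator monotonicity of the logarithm.

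\section{Preliminaries.}

Let $q:M(A)\to Q$ be the quotient map and fix a strictly positive element $e$ of $A$. For an open interval $U\subset(0,\infty)$, let $p(U)$ be the spectral projection $\chi_U(e)\in A^{**}$. We abbreviate $p((0,\delta))$ to $p_\delta$. The kernel projection of $e$ is $0$. Since $Ae$ and $eA$ are dense in $A$,
\[
\lim_{\delta\to0}\|ap_\delta\|=\lim_{\delta\to0}\|p_\delta a\|=0\qquad(a\in A).
\]
A \emph{sequence of bands} is a sequence of mutually disjoint open intervals $U_n\subset(0,\infty)$ with $\sup U_n\to0$.

We say that an ideal $J$ of $A$ \emph{has a local unit} if $(1-u)J=\{0\}$ for some $u\in A$. This is the condition from which the locally unital algebras of \cite{B} are built. The first two lemmas adapt arguments in \cite{B}.

\begin{lem}
An ideal $J$ has a local unit if and only if $p_\delta J=\{0\}$ for some $\delta>0$.
\end{lem}

\begin{proof}
If $p_\delta J=\{0\}$, take $u=f(e)$, where $f$ is continuous, $f(0)=0$ and $f=1$ on $[\delta,\infty)$. Conversely, let $(1-u)J=\{0\}$ and choose $\delta$ with $\|up_\delta\|<1$. If $a\in J$ and $f\in C_c((0,\delta))$, then $f(e)a\in J$, so $f(e)a=up_\delta f(e)a$. Hence $f(e)a=0$. As $p_\delta$ is a strong limit of such elements $f(e)$, we get $p_\delta a=0$.
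\end{proof}

\begin{lem}
Let $(U_n)$ and $(V_n)$ be sequences of bands, and let $(t_n)$ be a bounded sequence in $A$ with $t_n=p(U_n)t_np(V_n)$. Then $T=\sum t_n$ converges strictly in $M(A)$, and
\[
\|T\|=\sup\|t_n\|,\qquad \|q(T)\|=\limsup\|t_n\|.
\]
\end{lem}

\begin{proof}
For $m\ne n$ we have $t_m^*t_n=t_mt_n^*=0$, so the norm of a finite sum of distinct $t_n$ is the largest of their norms. The same holds for the $et_n$ and for the $t_ne$, whose norms tend to $0$. Hence the partial sums are bounded and strictly Cauchy, and $\|T\|=\sup\|t_n\|$. Discarding finitely many terms shows that $\|q(T)\|\le\limsup\|t_n\|$. For the opposite inequality, note that $\|T+a\|\ge\|p(U_n)(T+a)\|\ge\|t_n\|-\|p(U_n)a\|$ for $a\in A$.
\end{proof}

The next lemma is a standard use of quasi-central approximate identities.

\begin{lem}
Given finite sets $E_n\subset M(A)$, $n\ge1$, there are a sequence of bands $(U_n)$ and positive contractions $g_n\in C^*(e)$ with $g_n=g_np(U_n)$ such that
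\[
\|[g_n,z]\|<2^{-n}\quad\text{and}\quad\bigl|\,\|g_nzg_n\|-\|q(z)\|\,\bigr|<2^{-n}\qquad(z\in E_n).
\]
\end{lem}

\begin{proof}
Put $\delta_1=1$ and suppose that $\delta_n$ has been chosen. Consider the elements $f(e)$, where $f:[0,\infty)\to[0,1]$ is continuous, vanishes near $0$, and equals $1$ on $[\delta_n/2,\infty)$. They form a convex set containing an approximate identity of $A$. By \cite[3.12.14]{P1} this set contains an approximate identity $(u_\lambda)$ that is quasi-central in $M(A)$. For every $z\in M(A)$,
\[
\|(1-u_\lambda)z(1-u_\lambda)\|\to\|q(z)\|\quad\text{and}\quad\|u_\lambda zu_\lambda\|\to\|z\|.
\]
So $g_n=u_\mu(1-u_\lambda)$ satisfies the inequalities if we first take $\lambda$ large and then $\mu$ large. The function defining $g_n$ is supported in $U_n=(\delta_{n+1},\delta_n)$ for some $\delta_{n+1}$ with $0<\delta_{n+1}<\delta_n/2$.
\end{proof}

\begin{lem}
There is no non-zero projection $r\in Q$ with $rQr=\mathbb Cr$.
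\end{lem}

\begin{proof}
Let $r$ be a non-zero projection, let $X\ge0$ lift $r$, and apply Lemma 1.3 with $E_n=\{X\}$. Put $R=\sum g_{2n}^2$ and $T_0=\sum g_{2n}Xg_{2n}$. The commutators $[g_n,X]$ lie in $A$ and have summable norms, so $RX-T_0$ and $XR-T_0$ lie in $A$. Hence $q(T_0)\in rQr$, and $\|q(T_0)\|=1$ by Lemma 1.2. The odd indices give another norm one element $q(T_1)$ of $rQr$, and $T_0T_1=0$.
\end{proof}

We also need some facts about an arbitrary unital $C^*$-algebra $B$. Given representations $\pi_i$ of $B$ on Hilbert spaces $H_i$ and an ultrafilter on the index set, the ultraproduct representation $\sigma$ acts coordinatewise on the Hilbert space ultraproduct of the $H_i$. Unit vectors $\xi,\eta$ of that space are represented by families of unit vectors $\xi_i,\eta_i$, and
\begin{equation}\tag{1}
\ip{\sigma(b)\xi}{\eta}=\lim_i\ip{\pi_i(b)\xi_i}{\eta_i},\qquad\|\sigma(b)\|=\lim_i\|\pi_i(b)\|.
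\end{equation}
If all the $\pi_i$ are irreducible, we call $\sigma$ a \emph{limit representation}. In that case $\sigma\otimes\mathrm{id}_n$ is a limit representation of $M_n(B)$. Any ultrapower of $\sigma$ is also a limit representation, since an iterated ultraproduct is an ultraproduct along the product ultrafilter. We write $\sigma^\infty$ for the direct sum of countably many copies of $\sigma$.

An ideal $I$ of $B$ is \emph{primal} \cite{AB} if, whenever finitely many ideals have product $\{0\}$, one of them is contained in $I$. Primitive ideals are primal, and $\{0\}$ is primal exactly when $B$ is prime. We will use Glimm's lemma \cite[11.2.1]{D}: if $D$ is a subalgebra of $\mathcal B(H)$, then every state of $D$ that vanishes on the compact operators in $D$ is a weak$^*$ limit of vector states. Arguments related to the following one appear in \cite{AB} and \cite{F}.

\begin{lem}
Let $I$ be a primal ideal of $B$ and $\phi$ a linear functional of norm one on $B$ that vanishes on $I$. Then there are a limit representation $\sigma$ and unit vectors $\xi,\eta$ such that $\phi=\ip{\sigma^\infty(\cdot)\xi}{\eta}$. If $I=\{0\}$ and there is no non-zero projection $r\in B$ with $rBr=\mathbb Cr$, then $\sigma^\infty$ may be replaced by $\sigma$.
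\end{lem}

\begin{proof}
Let $F\subset B$ be finite and $\ep>0$. For $b\in F$ with $\|b+I\|>\ep$, the ideal generated by $(|b|-\|b+I\|+\ep)_+$ is not contained in $I$. So the product of these ideals is non-zero, and some irreducible representation $\pi$ vanishes on none of them. Then $\|\pi(b)\|\ge\|b+I\|-\ep$ for all $b\in F$. Taking an ultraproduct over the directed set of pairs $(F,\ep)$, we obtain a limit representation $\rho$ with $\ker\rho\subset I$.

By polar decomposition, $\phi$ is given by two unit vectors in the GNS representation of a state $\omega$ that vanishes on $I$. Regard $\omega$ as a state of $\rho(B)$, and let $K$ be the ideal of compact operators in $\rho(B)$. Write $\omega=\omega_1+\omega_2$, where $\omega_1$ is the canonical extension of $\omega|_K$ and $\omega_2$ is positive and vanishes on $K$. The functional $\omega_1$ is given by a positive trace class operator. By Glimm's lemma, $\omega_2$ is a multiple of a vector state of some ultrapower $\sigma$ of $\rho$. Since $\sigma$ contains $\rho$, it follows that $\omega$ is a vector state of $\sigma^\infty$. Thus $\sigma^\infty$ contains the GNS representation of $\omega$, which proves the first assertion.

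Under the extra hypotheses $\rho$ is faithful. Also $K=\{0\}$, because a minimal projection $r$ of $K$ would satisfy $r\rho(B)r=\mathbb Cr$. So $\omega=\omega_2$ is a vector state of $\sigma$.
\end{proof}

\section{Results and Concluding Remarks.}

In this section $B$ is an arbitrary unital $C^*$-algebra, while $A$, $Q$ and $q$ keep their previous meanings. We begin with the construction of almost commuting elements. What matters is that $W$ and $\gamma$ below do not depend on the representation.

\begin{lem}
Let $F$ be a finite set of unitaries in $B$ and $0<\ep\le1$. There are a finite subset $W$ of the group generated by $F$ and a number $\gamma>0$ with the following property. If $\pi$ is an irreducible representation and $\xi,\eta$ are unit vectors with $|\ip{\pi(w)\xi}{\eta}|<\gamma$ for all $w\in W$, then there is a positive contraction $h\in B$ such that
\[
\|[h,u]\|\le\ep\ \ (u\in F),\qquad\|\pi(h)\xi-\xi\|\le\ep,\qquad\|\pi(h)\eta\|\le\ep.
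\]
\end{lem}

\begin{proof}
We may assume that $F=F^*$ and that $F$ has $r\ge1$ elements. Choose $t\in(0,1)$ so small that
\[
\kappa=\frac{\log 2r}{\log(1+1/t)}\le\ep^2,\qquad\text{and put}\qquad\ell(s)=\frac{\log(1+s/t)}{\log(1+1/t)}.
\]
The function $\ell$ is concave and operator monotone on $[0,\infty)$. It maps $[0,1]$ onto itself, and $\ell(t)\le\kappa$ and $\ell(1/2)\ge1-\kappa$. Choose $L$ with $2^{-L}\le t$. Let $W$ consist of $1$ and the products of at most $L$ elements of $F$, and let $\gamma=\sqrt{t/2}$.

Given $\pi,\xi,\eta$, let $E$ be the span of $\xi$ and the vectors $\pi(w)^*\eta$, $w\in W$. By Kadison's transitivity theorem there is a self-adjoint $a\in B$ such that $\pi(a)$ agrees on $E$ with the projection onto $\mathbb C\xi$. Since $E$ is invariant under this projection, we can use functional calculus to arrange that $0\le a\le1$. Define
\[
\Phi(c)=\frac1r\sum_{u\in F}ucu^*,\qquad b=\sum_{k=0}^\infty2^{-k-1}\Phi^k(a),\qquad h=\ell(b).
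\]
Then $a/2\le b\le1$, so $h$ is a positive contraction.

Since $\Phi(b)=2b-a\le2b$, we have $ubu^*\le2rb$ for $u\in F$. Hence $u(1+b/t)u^*\le2r(1+b/t)$, and taking logarithms gives $uhu^*\le h+\kappa$. The same inequality for $u^*$ gives $h\le uhu^*+\kappa$. Thus $\|[h,u]\|\le\kappa\le\ep$.

For $k\le L$, the number $\ip{\pi(\Phi^k(a))\eta}{\eta}$ is an average of numbers
\[
\ip{\pi(a)\pi(w)^*\eta}{\pi(w)^*\eta}=|\ip{\pi(w)\xi}{\eta}|^2<t/2,\qquad w\in W.
\]
Therefore $\ip{\pi(b)\eta}{\eta}\le t/2+2^{-L-1}\le t$. By Jensen's inequality,
\[
\|\pi(h)\eta\|^2\le\ip{\pi(h)\eta}{\eta}\le\ell(t)\le\ep^2.
\]
Finally $h\ge\ell(a/2)$ and $\pi(a)\xi=\xi$, so
\[
\|\xi-\pi(h)\xi\|^2\le1-\ip{\pi(h)\xi}{\xi}\le1-\ell(1/2)\le\ep^2.\qedhere
\]
\end{proof}

\begin{lem}
Let $S$ be a subalgebra of $B$, $x\in B$, and $\sigma$ a limit representation of $B$. Let $y$ be an operator with $0\le y\le1$ that commutes with $\sigma(S)$. For every finite $F\subset S$ and $\ep>0$ there is a positive contraction $h\in B$ with
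\[
\|[h,s]\|\le\ep\ \ (s\in F),\qquad\|[h,x]\|\ge\|[y,\sigma(x)]\|-\ep.
\]
\end{lem}

\begin{proof}
Since $S$ is spanned by its unitaries, we may assume that $F$ consists of unitaries. Put $c=\|[y,\sigma(x)]\|$. We may also assume that $\ep<\min(1,c)$, the case $c=0$ being trivial. As $y=\int_0^1\chi_{(s,1]}(y)\,ds$, some projection $p$ commuting with $\sigma(S)$ satisfies $\|[p,\sigma(x)]\|>c-\ep/2$. This norm is the larger of $\|(1-p)\sigma(x)p\|$ and $\|p\sigma(x)(1-p)\|$. So there are unit vectors $\xi_0,\eta_0$ with
\[
\ip{\sigma(S)\xi_0}{\eta_0}=\{0\},\qquad|\ip{\sigma(x)\xi_0}{\eta_0}|>c-\ep/2.
\]

Let $W\subset S$ and $\gamma$ be given by Lemma 2.1 for $F$ and $\ep'=\ep/(1+4\|x\|)$. By (1), there are an irreducible $\pi$ and unit vectors $\xi,\eta$ such that $|\ip{\pi(w)\xi}{\eta}|<\gamma$ for $w\in W$ and $|\ip{\pi(x)\xi}{\eta}|>c-\ep/2$. For the element $h$ of Lemma 2.1, the number $\ip{\pi(xh-hx)\xi}{\eta}$ differs from $\ip{\pi(x)\xi}{\eta}$ by at most $2\ep'\|x\|\le\ep/2$.
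\end{proof}

The next lemma converts approximate commutation into exact commutation. It is a form of the countable degree-1 saturation of coronas proved by Farah and Hart \cite{FH}, and we derive it from Lemma 1.2.

\begin{lem}
Let $S$ be a separable subalgebra of $Q$, $x\in Q$, and $\sigma$ a limit representation of $Q$. Let $y$ be an operator with $0\le y\le1$ that commutes with $\sigma(S)$. Then there is a positive contraction $h\in S'$ with $\|[h,x]\|\ge\|[y,\sigma(x)]\|$.
\end{lem}

\begin{proof}
By Lemma 2.2 there are positive contractions $h_n\in Q$ such that $[h_n,s]\to0$ for all $s\in S$ and $\limsup\|[h_n,x]\|\ge\|[y,\sigma(x)]\|$. Lift them to positive contractions $Y_n\in M(A)$. Let $z_1$ lift $x$, and let $z_2,z_3,\dots$ lift a dense sequence in $S$. Apply Lemma 1.3 with $E_n=\{z_k,\,[Y_n,z_k]:k\le n\}$, and put $T=\sum g_nY_ng_n$. This is a positive contraction in $M(A)$.

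For fixed $k$, the elements
\[
[g_nY_ng_n,z_k]-g_n[Y_n,z_k]g_n=g_nY_n[g_n,z_k]+[g_n,z_k]Y_ng_n
\]
lie in $A$ and have summable norms. So $[T,z_k]$ equals $\sum_ng_n[Y_n,z_k]g_n$ modulo $A$. By Lemmas 1.2 and 1.3,
\[
\|[q(T),q(z_k)]\|=\limsup_n\|g_n[Y_n,z_k]g_n\|=\limsup_n\|[h_n,q(z_k)]\|.
\]
Thus $h=q(T)$ has the required properties.
\end{proof}

We now decide when $Q$ is prime. The multiplier $T$ in the second half of the proof is the two-sided counterpart of the element constructed in \cite[Lemma 2.1]{B}.

\begin{lem}
The corona $Q$ is prime if and only if, whenever $J$ and $K$ are ideals of $A$ with $JK=\{0\}$, one of $J$ and $K$ has a local unit.
\end{lem}

\begin{proof}
Suppose that $JK=\{0\}$ and that neither ideal has a local unit. By Lemma 1.1, for each $\delta>0$ there are $a\in J$ and $f\in C_c((0,\delta))$ with $f(e)a\ne0$. Normalizing elements of the form $f(e)aa^*f(e)^*$, we find a sequence of bands $(U_n)$ and norm one elements $a_n\in J$ with $a_n=p(U_n)a_np(U_n)$. Choose $b_n\in K$ in the same way. By Lemma 1.2, $\sum a_n$ and $\sum b_n$ have non-zero images $x$ and $y$ in $Q$. Since $a_mM(A)b_n\subset J\cap K=\{0\}$ for all $m$ and $n$, we have $xQy=\{0\}$. So $Q$ is not prime.

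Now assume the condition on ideals, and let $x,y\in Q$ be positive of norm one. We must show that $xQy\ne\{0\}$. Lift $x,y$ to positive contractions $X,Y$, and apply Lemma 1.3 with $E_n=\{X,Y\}$. The elements $X_n=g_nXg_n$ and $Y_n=g_nYg_n$ have norm greater than $1/2$.

Fix $N$. By Lemma 1.1, the ideal generated by $\{(X_n-\frac12)_+:n\ge N\}$ has no local unit, and neither does the corresponding ideal for $Y$. So these two ideals are not orthogonal. Hence there are $m,n\ge N$ and an irreducible representation $\pi$ of $A$ with $\|\pi(X_m)\|>1/2$ and $\|\pi(Y_n)\|>1/2$. Kadison's transitivity theorem then gives a contraction $c\in A$ with $\|X_mcY_n\|>1/4$.

We can therefore choose strictly increasing sequences $(m_k)$, $(n_k)$ and contractions $c_k\in A$ with $\|X_{m_k}c_kY_{n_k}\|>1/4$. Put $G_k=g_{m_k}$, $H_k=g_{n_k}$ and $t_k=G_kc_kH_k$. By Lemma 1.2, $T=\sum t_k$ is a contraction in $M(A)$. We have $G_kTH_k=G_kt_kH_k$, and both $\|[G_k,X]\|$ and $\|[H_k,Y]\|$ are less than $2^{-k}$. It follows that
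\[
\|G_kXTYH_k\|\ge\|G_kXt_kYH_k\|-2^{2-k}=\|X_{m_k}c_kY_{n_k}\|-2^{2-k}>\tfrac14-2^{2-k}.
\]
Since $\|G_ka\|\to0$ for every $a\in A$, this shows that $XTY\notin A$. Thus $xq(T)y\ne0$.
\end{proof}

\begin{thm}
Let $Q$ be the corona of a non-unital, $\sigma$-unital $C^*$-algebra, $S$ a separable subalgebra of $Q$, and $x\in Q$. Define $D_x:S'\to Q$ by $D_x(h)=[h,x]$. Then
\[
\tfrac12\|D_x\|_{\rm cb}=\sup_P\dist(x,S+P)=\sup_I\dist(x,S+I),
\]
where $P$ runs over the primitive ideals of $Q$ and $I$ over the primal ideals. Consequently
\[
S''=\bigcap_P(S+P)=\bigcap_I(S+I).
\]
\end{thm}

\begin{proof}
If $h\in M_n(S')$ and $s\in S$, then $[h,x\otimes1_n]=[h,(x-s)\otimes1_n]$. So the image of this commutator in $M_n(Q/P)$ has norm at most $2\|h\|\dist(x,S+P)$. Taking the supremum over $P$ shows that the first of the three quantities is at most the second. The second is at most the third because primitive ideals are primal.

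Let $I$ be primal and suppose that $d=\dist(x,S+I)>0$. Choose a functional $\phi$ of norm one that vanishes on $S+I$ and has $\phi(x)=d$. Write $\phi=\ip{\sigma^\infty(\cdot)\xi}{\eta}$ as in Lemma 1.5. The projection $p$ onto the closure of $\sigma^\infty(S)\xi$ commutes with $\sigma^\infty(S)$, fixes $\xi$ and annihilates $\eta$. Hence
\begin{equation}\tag{2}
\|[p,\sigma^\infty(x)]\|\ge|\ip{(\sigma^\infty(x)p-p\sigma^\infty(x))\xi}{\eta}|=d.
\end{equation}
Let $y_n$ be the compression of $p$ to the first $n$ summands. It is a positive contraction commuting with $\sigma(S)\otimes1_n$. Also $[y_n,\sigma(x)\otimes1_n]$ is the compression of $[p,\sigma^\infty(x)]$, so $\sup_n\|[y_n,\sigma(x)\otimes1_n]\|\ge d$.

Now $M_n(Q)$ is the corona of $M_n(A)$, and the commutant of $S\otimes1_n$ in it is $M_n(S')$. Lemma 2.3, applied to $\sigma\otimes\mathrm{id}_n$, gives a positive contraction $h\in M_n(S')$ with
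\[
\|[h,x\otimes1_n]\|\ge\|[y_n,\sigma(x)\otimes1_n]\|.
\]
Since $2h-1$ is a contraction, $\|D_x\|_{\rm cb}\ge2d$. This proves the formula. The last statement follows because the algebras $S+I$ are closed, and $x\in S''$ means that $D_x=0$.
\end{proof}

For $S=\mathbb C1$ this should be compared with Somerset's computation \cite{S} of the norms of inner derivations by means of primal ideals. We can now answer the title question.

\begin{thm}
For a non-unital, $\sigma$-unital $C^*$-algebra $A$ with corona $Q$, the following are equivalent.
\begin{itemize}
\item[(i)] $S''=S$ for every separable subalgebra $S$ of $Q$.
\item[(ii)] $Q$ is prime.
\item[(iii)] Of any two orthogonal ideals of $A$, at least one has a local unit.
\item[(iv)] For every separable subalgebra $S$ of $Q$ and every $x\in Q$,
\[
\dist(x,S)=\max\{\|[h,x]\|:h\in S',\ 0\le h\le1\}.
\]
\end{itemize}
\end{thm}

\begin{proof}
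Lemma 2.4 says that (ii) and (iii) are equivalent, and clearly (iv) implies (i).

Assume (ii). If $h\in S'$ is a positive contraction and $s\in S$, then
\[
\|[h,x]\|=\|[h-\tfrac12,x-s]\|\le\|x-s\|.
\]
So it remains to find $h$ with $\|[h,x]\|\ge d=\dist(x,S)$, and we may assume $d>0$. The ideal $\{0\}$ is primal. By Lemma 1.4 and the last assertion of Lemma 1.5, the argument leading to (2) works with $\sigma$ in place of $\sigma^\infty$. Lemma 2.3 with $y=p$ then gives $h$. Thus (iv) holds.

Finally suppose that $Q$ has non-zero ideals $J,K$ with $JK=\{0\}$. Choose positive elements $a\in J$ and $b\in K$ of norm one, and let $S=C^*(1,a+b)$. If $h\in S'$, then $[h,a]=-[h,b]\in J\cap K=\{0\}$. So $a\in S''$. Choose states $\phi,\psi$ with $\phi(a)=\psi(b)=1$. Both take the value $1$ at the positive contraction $a+b$, so they restrict to the same character of $S$. But $\psi(a)=0$. Hence $a\notin S$, and (i) fails.
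\end{proof}

The first case of the next corollary is the answer to Pedersen's question.

\begin{cor}
Let $A$ be non-unital and $\sigma$-unital. If its corona $Q$ is simple, or if $A$ is prime, then $S''=S$ for every separable subalgebra $S$ of $Q$. In particular $S$ and $S'$ have the same center.
\end{cor}

\begin{cor}
If $A$ is non-zero, stable and $\sigma$-unital, then every separable subalgebra of its corona is its own bicommutant if and only if $A$ is prime.
\end{cor}

\begin{proof}
Write $A=A_0\otimes\mathcal K$. A non-zero ideal contains $b\otimes e_{nn}$ for some $b\ne0$ and all $n$, and $u(b\otimes e_{nn})\to0$ for every $u\in A$. So no non-zero ideal has a local unit, and (iii) says that $A$ is prime.
\end{proof}

When $Q$ is not prime, one might expect $S''$ to be generated by $S$ and the center $Z$ of $Q$. We can say exactly when this is so. Call primitive ideals $P_1,P_2$ \emph{separated} if there are ideals $J\not\subset P_1$ and $K\not\subset P_2$ with $JK=\{0\}$. We use the theorem of Longo \cite{L} and Popa \cite{Po} that a subalgebra of a separable unital $C^*$-algebra which separates the factorial states is the whole algebra.

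\begin{prop}
We have $S''=C^*(S,Z)$ for every separable subalgebra $S$ of $Q$ if and only if $P_1\cap Z\ne P_2\cap Z$ whenever $P_1$ and $P_2$ are separated primitive ideals of $Q$.
\end{prop}

\begin{proof}
Suppose that $P_1,P_2$ are separated by $J,K$ and that $P_1\cap Z=P_2\cap Z$. In the last paragraph of the proof of Theorem 2.6 we can choose $a$ and $b$ with $\|a+P_1\|=\|b+P_2\|=1$, and then choose $\phi$ vanishing on $P_1$ and $\psi$ vanishing on $P_2$. These states restrict to the same character of $C^*(S,Z)$. So $a\in S''\setminus C^*(S,Z)$.

Conversely, assume the condition. Clearly $C^*(S,Z)\subset S''$. Let $x\in S''$ and $D=C^*(S,x)$. Fix a maximal ideal $m$ of $Z$, and let $G$ be the ideal of $Q$ that it generates. Any two primitive ideals $P_1,P_2$ containing $G$ meet $Z$ in $m$, so they are not separated.

It follows that $P_1\cap P_2$ is primal. Indeed, suppose that finitely many ideals, none contained in $P_1\cap P_2$, had product $\{0\}$. Then the product of those not contained in $P_1$ and the product of the others would separate $P_1$ from $P_2$, an empty product being $Q$. Theorem 2.5 now gives
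\begin{equation}\tag{3}
D=S+(D\cap P_1\cap P_2).
\end{equation}

Since $D$ is separable, the kernel of a factorial representation of $D/(D\cap G)$ is primitive. Extending a pure state to $Q/G$, we see that this kernel contains the image of $D\cap P$ for some primitive ideal $P\supset G$. By (3), two factorial states of $D/(D\cap G)$ that agree on the image of $S$ are therefore equal. The Longo--Popa theorem gives $s_m\in S$ with $x-s_m\in G$.

Let $\ep>0$. Approximate $x-s_m$ by a finite sum of elements $zc$ with $z\in m$ and $c\in Q$. This shows that $\|x-s_m+P\|<\ep$ for all primitive $P$ such that $P\cap Z$ lies in a certain neighborhood of $m$ in the spectrum of $Z$. Take a finite partition of unity $(z_i)$ in $Z$ subordinate to such neighborhoods of points $m_i$. Then $x-\sum z_is_{m_i}$ has norm at most $\ep$ in every irreducible representation. Hence $x\in C^*(S,Z)$.
\end{proof}

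\begin{example}
The condition in Proposition 2.9 can fail, so the formula in Theorem 2.5 cannot in general be replaced by $C^*(S,Z)$. Let $B$ consist of the sequences $b=(b_n)$ in $M_2$ such that
\[
b_{2n}\to\operatorname{diag}(\lambda_1(b),\lambda_2(b)),\qquad b_{2n+1}\to\operatorname{diag}(\lambda_2(b),\lambda_3(b))
\]
for some scalars $\lambda_i(b)$. Let $A=c_0(B)$, so that $Q=\ell_\infty(B)/c_0(B)$. Taking limits of $\lambda_1$ and $\lambda_3$ along a fixed free ultrafilter gives characters $\chi_1$ and $\chi_3$ of $Q$. Their kernels are separated by the ideals of elements supported on even $n$ and on odd $n$.

On the other hand, commuting $b$ with an off-diagonal matrix unit in a single distant coordinate shows that
\[
|\lambda_1(b)-\lambda_3(b)|\le2\sup_{\|c\|\le1}\|[b,c]\|.
\]
The right side tends to $0$ along any sequence in $B$ that represents a central element of $Q$. So $\chi_1$ and $\chi_3$ agree on $Z$.
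\end{example}

Lemmas 1.5, 2.1 and 2.2 did not involve coronas, and they also determine approximate bicommutants. For a subalgebra $S$ of $B$, the \emph{approximate bicommutant} is the set of $x\in B$ such that $[h_\lambda,x]\to0$ for every bounded net $(h_\lambda)$ in $B$ with $[h_\lambda,s]\to0$ for all $s\in S$. Hadwin computed it for $B=\mathcal B(H)$ in \cite{H1}, and for commutative subalgebras of a larger class of algebras in \cite{H2}.

\begin{prop}
For any subalgebra $S$ of a unital $C^*$-algebra $B$, the approximate bicommutant of $S$ is $\bigcap_I(S+I)$, where $I$ runs over the primal ideals of $B$.
\end{prop}

\begin{proof}
Suppose that $x\notin S+I$ with $I$ primal. By the Hahn--Banach theorem and Lemma 1.5, there is a limit representation $\sigma$ such that $\sigma(x)$ is not in the ultraweak closure of $\sigma(S)$. So some positive contraction commutes with $\sigma(S)$ but not with $\sigma(x)$. By Lemma 2.2, $x$ is not in the approximate bicommutant.

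Conversely, let $(h_\lambda)$ be a bounded net that asymptotically commutes with $S$ but not with $x$. Passing to a subnet, choose $c>0$ and irreducible representations $\pi_\lambda$ with $\|\pi_\lambda([h_\lambda,x])\|>c$. Let $\sigma$ be their ultraproduct along an ultrafilter containing the tails. The operator defined by $(\pi_\lambda(h_\lambda))$ commutes with $\sigma(S)$ but not with $\sigma(x)$. So $x\notin S+\ker\sigma$. If finitely many ideals have product $\{0\}$, then each $\pi_\lambda$ vanishes on one of them, and hence so does $\sigma$. Thus $\ker\sigma$ is primal.
\end{proof}

Finally, suppose that $B$ is countably degree-1 saturated in the sense of \cite{FH}, and let $(s_k)$ be dense in $S$. If $x$ is not in the approximate bicommutant, then for some $c>0$ the conditions
\[
\|h\|\le1,\qquad\|[h,s_k]\|=0\ \ (k\ge1),\qquad c\le\|[h,x]\|\le2\|x\|
\]
are approximately finitely satisfiable. They have degree one in $h$, so they have a common solution in $B$. Thus the relative bicommutant of a separable subalgebra equals its approximate bicommutant. By Proposition 2.11, every separable subalgebra of a prime, unital, countably degree-1 saturated $C^*$-algebra is its own relative bicommutant. This includes both Voiculescu's theorem and the bicommutant theorem of \cite{F}.

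\begin{thebibliography}{KM}

\bibitem[AB]{AB} R.~J. Archbold and C.~J.~K. Batty, \emph{On factorial states of operator algebras, III}, J. Operator Theory 15 (1986), 53--81.

\bibitem[Ar]{Ar} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

\bibitem[B]{B} L.~G. Brown, \emph{When is every quasi-multiplier a multiplier?}, arXiv preprint, December 2018.

\bibitem[D]{D} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[F]{F} I. Farah, \emph{A new bicommutant theorem}, Pacific J. Math. 288 (2017), 69--85.

\bibitem[FH]{FH} I. Farah and B. Hart, \emph{Countable saturation of corona algebras}, C. R. Math. Acad. Sci. Soc. R. Can. 35 (2013), 35--56.

\bibitem[GN]{GN} T. Giordano and P.~W. Ng, \emph{A relative bicommutant theorem: the stable case of Pedersen's question}, Adv. Math. 342 (2019), 1--13.

\bibitem[H1]{H1} D. Hadwin, \emph{An asymptotic double commutant theorem for $C^*$-algebras}, Trans. Amer. Math. Soc. 244 (1978), 273--297.

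\bibitem[H2]{H2} D. Hadwin, \emph{Approximate double commutants in von Neumann algebras and $C^*$-algebras}, Oper. Matrices 8 (2014).

\bibitem[KM]{KM} D. Kucerovsky and M. Mathieu, \emph{Double relative commutants in coronas of separable $C^*$-algebras}, arXiv preprint.

\bibitem[L]{L} R. Longo, \emph{Solution of the factorial Stone--Weierstrass conjecture}, Invent. Math. 76 (1984), 145--155.

\bibitem[P1]{P1} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem[P2]{P2} G.~K. Pedersen, \emph{The corona construction}, in Operator Theory: Proceedings of the 1988 GPOTS--Wabash Conference, Pitman Res. Notes Math. Ser. 225, 1990, 49--92.

\bibitem[Po]{Po} S. Popa, \emph{Semiregular maximal abelian $*$-subalgebras and the solution to the factor state Stone--Weierstrass problem}, Invent. Math. 76 (1984), 157--161.

\bibitem[S]{S} D.~W.~B. Somerset, \emph{Inner derivations and primal ideals of $C^*$-algebras}, J. London Math. Soc. (2) 50 (1994), 568--580.

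\bibitem[V]{V} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. 21 (1976), 97--113.

\end{thebibliography}

\end{document}
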